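\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,geometry}
\DeclarePairedDelimiter{\ceil}{\lceil}{\rceil}
\DeclarePairedDelimiter{\floor}{\lfloor}{\rfloor}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\newcommand{\Ent}{\mathrm H}

\begin{document}
\title[Stable Nikodym Bounds on Generic Manifolds]{Stable Nikodym Maximal Function Bounds over Generic Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is an absolute constant $c>0$ such that, on every closed manifold of dimension $d\ge3$ and for an open dense set of smooth metrics, the Nikodym maximal function obeys the Euclidean $L^p\to L^{(d-1)p'}$ bounds for $p\le\frac{d+1}2+c(d-1)$. Thus a generic metric beats the examples of Minicozzi--Sogge and Sogge--Xi--Xu by a margin proportional to the dimension. For the same metrics the bounds fail when $p>\frac{3d+2}5$. As a consequence of the positive result, the oscillatory integral operator whose phase is the distance function has optimal decay for $p\ge2+\frac{16}{(6+c)(d-1)}$. This lowers the leading constant $\frac83$ in the universal range of Guth, Hickman and Iliopoulou.
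\end{abstract}
\maketitle

\section{Introduction}

A Nikodym set is a small set that can be reached along a line from every point of a large set. Its size is governed by a maximal function, which makes sense on any Riemannian manifold. Throughout, $(M,g)$ is smooth and closed, of dimension $d\ge3$. We write $m=d-1$, and we fix a positive number $\beta$ smaller than half the injectivity radius.

\begin{definition}\label{defmax}
The Nikodym maximal function of $f$ is
\[f^{**}_\delta(x)=\sup_T\frac1{|T|}\int_T|f|,\]
where $T$ runs over the $\delta$-neighborhoods of geodesic segments of length $\beta$ through $x$.
\end{definition}

The problem is to decide for which $p$ one has, for every $\eps>0$,
\begin{equation}\label{N}
\|f^{**}_\delta\|_{L^q}\le C_\eps\delta^{1-\frac dp-\eps}\|f\|_{L^p},\qquad q=(d-1)p'.
\end{equation}
This is trivial for $p=1$, and by interpolation the admissible $p$ form an interval.

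In $\R^d$ the problem is equivalent to the one for the Kakeya maximal function $f^*_\delta$. Elementary arguments give $p=\frac{d+1}2$, and Wolff \cite{Wo} reached $p=\frac{d+2}2$. Bourgain \cite{B99} was the first to obtain a gain proportional to $d$. We shall use the following improvement of his result.

\begin{theorem}[Katz and Tao \cite{KT}]\label{KT}
In $\R^d$, the Kakeya maximal function $f^*_\delta$ satisfies \eqref{N} with $p=\frac{4d+3}7$ and $q=d+\frac34$.
\end{theorem}

Wang and Zahl \cite{WZ} have since proved the Kakeya set conjecture in $\R^3$. A recent manuscript of OpenAI \cite{OA} proves the Euclidean local smoothing conjecture, which implies \eqref{N} in $\R^d$ for all $p\le d$. We use neither result.

On manifolds of constant curvature, Wolff's bound was established by Sogge \cite{So} and Xi \cite{Xi}. Such bounds are fragile.

\begin{theorem}[Minicozzi and Sogge \cite{MS}; Sogge, Xi and Xu \cite{SXX}]\label{unstable}
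Estimate \eqref{N} holds with $p=\frac{d+1}2$ for every metric. If $(M,g)$ contains a piece of a totally geodesic submanifold of dimension $\ceil{\frac{d+1}2}$, then \eqref{N} fails for all $p>\ceil{\frac{d+1}2}$ for certain metrics arbitrarily close to $g$.
\end{theorem}

One therefore wants to know which bounds survive perturbation, and what happens for a typical metric. Most of what is known concerns $d=3$. Sogge \cite{So} obtained the dimension bound $\frac73$ under a chaotic curvature hypothesis, and Dai, Gong, Guo and Zhang \cite{DGGZ} proved oscillatory integral estimates under finite contact order conditions. Dai, Gong and Guo \cite{DGG} showed that Sogge's hypothesis cannot hold along every geodesic, and obtained the dimension bound $2+\frac1{11}$ for generic analytic three-manifolds. See also \cite{CGG,GGNSZ,N1}.

In higher odd dimensions, Guo, Liu and Xi \cite{GLX} proved that the Kakeya sets of a generic H\"ormander phase have dimension strictly above $\frac{d+1}2$. Nadjimzadah \cite{N2} showed that the Euclidean conjecture in all dimensions gives full dimension for a dense class of families of polynomial curves. As far as we know, no gain proportional to $d$ in \eqref{N} was available on any open set of metrics.

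We prove such a gain under the following condition.

\begin{definition}\label{deftw}
A metric is \emph{twisted} if, for $1\le w\le m$ and any linearly independent normal Jacobi fields $J_1,\dots,J_w$ along a geodesic, $J_1\wedge\dots\wedge J_w$ vanishes at each point to order at most
\[N(w)=\Big\lfloor\frac{8mw}{m-w+1}\Big\rfloor .\]
\end{definition}

This rules out totally geodesic submanifolds of dimensions $2,\dots,d-1$ in a quantitative way. It is related to the contact orders of \cite{DGGZ} and to the exceptional geodesics of Lytchak and Petrunin \cite{LP}. What matters for us is that $N(w)=O(w)$, uniformly in $d$, when $w$ is at most a fixed fraction of $m$.

\begin{theorem}\label{main}
Let $c=10^{-9}$. On every closed manifold of dimension $d\ge3$, the twisted metrics form an open dense set in the $C^\infty$ topology. For each twisted metric, \eqref{N} holds when
\[1\le p\le\frac{d+1}2+c(d-1),\]
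and it fails when $p>\frac{3d+2}5$.
\end{theorem}

Next consider the operator
\[S_\lambda f(x)=\int_Me^{i\lambda d_g(x,y)}a(x,y)f(y)\,dy,\]
where $a$ is smooth and compactly supported in $\{0<d_g<\beta\}$. Guth, Hickman and Iliopoulou \cite{GHI} proved that
\begin{equation}\label{osc}
\|S_\lambda f\|_{L^p}\le C_\eps\lambda^{-\frac dp+\eps}\|f\|_{L^p}
\end{equation}
for $p\ge2+\frac8{3d-3}$ if $d$ is odd, and for $p\ge2+\frac8{3d-2}$ if $d$ is even. By \cite{MS,SXX} these ranges cannot be enlarged for general metrics.

\begin{theorem}\label{mainosc}
For every twisted metric, \eqref{osc} holds when $p\ge2+\frac{16}{(6+c)(d-1)}$.
\end{theorem}

We have not optimized $c$; the point is that it does not depend on $d$. Both theorems go beyond the counterexamples of \cite{MS,SXX} in every odd dimension, and in every sufficiently large even dimension. We do not determine the exact critical exponents. Nor do we decide whether Nikodym sets have full dimension for generic metrics.

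The gain can be understood by counting parameters. The exponent $\frac{d+1}2$ expresses the fact that two points determine a geodesic. To improve on it, look at the directions of those geodesics in a given family that pass through a typical point. If they spread over noticeably more than $m/2$ dimensions, a multilinear Kakeya inequality on $M$ gives a gain. Otherwise these geodesics lie near a submanifold of dimension at most about $m/2$ in the $2m$-dimensional \emph{space of geodesics}. For a twisted metric, the submanifolds attached to three points of one geodesic are essentially independent. A trilinear inequality in the space of geodesics then replaces the exponent $2$ of the two-point argument by about $\frac32$. This does not help for short segments inside one thin tube, where the twisting is invisible. There we compare with straight lines and use Theorem \ref{KT}.

The alternative between spread and concentrated directions is borrowed from Bourgain and Guth \cite{BG}, and the two-ends reduction from Wolff \cite{Wo}. The multilinear inequality is Zhang's extension \cite{Zh} of \cite{BCT,Gu}. We pass to its entropy form by the duality used in \cite{CCE}.

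In Section 2 we show that twisted metrics are generic, and in Section 3 we give the counterexample. Section 4 reduces \eqref{N} to an entropy inequality. Section 5 proves that inequality in the model case of a thin tube, and Section 6 proves it in general. Section 7 treats oscillatory integrals.

\section{Genericity of Twisted Metrics}

In a parallel frame, normal Jacobi fields solve $J''=-R(t)J$, where $R(t)=\sum_jR_jt^j$ is a symmetric $m\times m$ matrix. Fix $w$ and put $N=N(w)$. Let $\Sigma_w$ be the set of jets $(R_0,\dots,R_N)$ for which some $w$ independent solutions have a wedge product that is $O(t^{N+1})$. This set is semialgebraic and $O(m)$-invariant. It is closed because the Grassmannian is compact.

\begin{lemma}\label{codim}
$\Sigma_w$ has codimension at least $2m+2$.
\end{lemma}

\begin{proof}
Arrange the solutions as the columns of an $m\times w$ matrix $J(t)=\sum_kJ_kt^k$, where now $J_k$ denotes a Taylor coefficient. Independence means that $\ker J_0\cap\ker J_1=0$. For $k\ge1$ put
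\begin{gather*}
\mathcal P_k=\{b\in\R^w[t]:Jb=O(t^k)\},\qquad C_k=\{b(0):b\in\mathcal P_k\},\\
U_k=\{[t^k](Jb):b\in\mathcal P_k,\ b(0)=0\},
\end{gather*}
where $[t^k]$ denotes the coefficient of $t^k$. Let $i_k=\dim C_k$. The Smith normal form of $J$ shows that $\dim U_k=w-i_k$, and that the wedge product vanishes to order $\sum_{k\ge1}i_k$. Since $i_k$ is nonincreasing, on $\Sigma_w$ we have $\sum_{k=1}^{N+1}i_k\ge N+1$.

Fix $(J_0,J_1)$ and the flag $C_1\supset\dots\supset C_{N+1}$. Let $3\le k\le N$, and suppose that $R_0,\dots,R_{k-4}$ have been chosen. Any $b=\sum b_jt^j\in\mathcal P_k$ satisfies $J_0b_0=0$ and $J_0b_1=-J_1b_0$. The recursion $k(k-1)J_k=-\sum_jR_jJ_{k-2-j}$ therefore shows that $\mathcal P_k$ is already determined, and that for $b\in\mathcal P_k$,
\[[t^k](Jb)=\frac2{k(k-1)(k-2)}R_{k-3}J_1b_0+\big(\text{terms that are already determined}\big).\]
In particular $U_k$ is determined. Now $b_0\in C_{k+1}$ exactly when $[t^k](Jb)\in U_k$. Hence the block of $R_{k-3}$ that maps $V=J_1C_{k+1}$ to $U_k^\perp$ is prescribed. We have $\dim V=i_{k+1}$ and $V\subset\operatorname{Im}J_0\subset U_k$. So this is an off-diagonal block, and prescribing it imposes $i_{k+1}(m-w+i_k)$ independent conditions on the symmetric matrix $R_{k-3}$.

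Summing over $k$, we find at least $(m-w+1)(N+1-3w)\ge5mw$ conditions. The space spanned by the solutions, together with the flag in it, depends on at most $w(2m-w)+w^2=2mw$ parameters. The codimension is thus at least $3mw\ge2m+2$.
\end{proof}

The jet $(R_0,\dots,R_N)$ is a smooth semialgebraic function of the $(N+2)$-jet of $g$ at a point and of an orthonormal frame there. This function is a submersion. Indeed, in Fermi coordinates $(t,x)$, adding $-\langle A(t)x,x\rangle\,dt^2$ to $g$ preserves the central geodesic and its parallel frames, and adds $A(t)$ to $R(t)$.

The unit tangent vector ranges over $m$ parameters. By Lemma \ref{codim} and the $O(m)$-invariance, the jets of metrics at a point that violate Definition \ref{deftw} form a semialgebraic set of codimension at least $m+2>d$. By Thom's transversality theorem, a dense set of metrics avoids this set at every point. Openness follows because each $\Sigma_w$ is closed and the frame bundle is compact. This proves the first assertion of Theorem \ref{main}.

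\section{Failure of Nikodym Bounds Beyond $\frac{3d+2}5$}

The example is a local compression of the kind introduced in \cite{B91,MS}. Let $g$ be twisted, take Fermi coordinates $(t,x)$ along a geodesic, and let $e_1$ be an eigenvector of $R(0)$. Let $J_1$ and $J_2$ be the Jacobi fields with initial data $(e_1,0)$ and $(0,e_1)$. Their components orthogonal to $e_1$ are $O(t^3)$ and $O(t^4)$ respectively.

Since $g$ is twisted, $J_1\wedge J_2\ne0$ at some time in $(0,\beta/2)$. There are no conjugate points in this range. So we can choose fields $J_3,\dots,J_m$ vanishing at $t=0$ such that $J_1\wedge\dots\wedge J_m\ne0$ on an interval $I\subset(0,\beta/2)$.

Let $\delta=r^8$. Consider the geodesics with the same initial data as $\sum b_iJ_i$, where
\[|b_1|\le r^5,\qquad|b_2|\le r^4,\qquad|b_i|\le r^7\quad(i\ge3).\]
They are graphs $x(t)=\sum b_iJ_i(t)+O(\delta)$. For $|t|\le r$, their $\delta$-neighborhoods lie in a box $E$ of dimensions comparable to $r\times r^5\times\delta\times\dots\times\delta$. Thus $|E|\sim r^{8m-2}$. For $t\in I$ the map $b\mapsto x(t)$ is a local diffeomorphism, so the geodesics sweep out a set of measure $\sim r^{7m-5}$. On that set $(\chi_E)^{**}_\delta\gtrsim r$.

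Write $p=1+\alpha m$, so that $p/q=\alpha$. Letting $r\to0$ in \eqref{N} gives
\[p+\alpha(7m-5)\ge8(p-d)+8m-2,\]
which says that $\alpha\le\frac35$. This proves the last assertion of Theorem \ref{main}.

\section{Reduction to an Entropy Inequality}

From now on $g$ is twisted, $\alpha=\frac12+c$, and $\delta$ is dyadic.

\subsection{Discretization}
Take Fermi coordinates $(t,x)\in\R\times\R^m$ about a geodesic segment slightly longer than $2\beta$. The nearby geodesics have no conjugate points, and they are graphs of solutions of a smooth equation $\ddot x=\Phi(t,x,\dot x)$. We call a small family of such graphs a \emph{chart}. Finitely many charts contain all the segments in Definition \ref{defmax}.

\begin{proposition}\label{disc}
Let $\mathcal Z$ be a set of geodesics in a chart whose positions at some time $t_0$ are $\delta$-separated. Let $E\subset\delta\Z^d$ and $\tau\ge\delta$. Suppose that each geodesic in $\mathcal Z$ is within $O(\delta)$ of $E$ at $\tau/\delta$ or more times $t\in\delta\Z$. Then for every $\eps>0$, uniformly in $t_0$,
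\begin{equation}\label{D}
\#E\gtrsim_\eps\delta^\eps\,\frac\tau\delta\,\big(\tau^m\#\mathcal Z\big)^\alpha .
\end{equation}
\end{proposition}

For $p=1+\alpha m$, this is the restricted weak type form of \eqref{N} on the slice $t=t_0$. Replace $f$ by its averages over $\delta$-cubes, and split $f$ and $f^{**}_\delta$ into $O(\log\frac1\delta)$ dyadic levels. This gives the strong estimate on each slice, and integration in $t_0$ gives \eqref{N}. So Proposition \ref{disc} completes the proof of Theorem \ref{main}.

After enlarging $E$ by a bounded factor, we may assume that at each of the given times the lattice point nearest to the geodesic belongs to $E$. Let $Y$ be the set of these times for one geodesic, and fix a small $\eta>0$. Choose a dyadic interval $J$, of length between $\delta$ and a small constant, that maximizes $\#(Y\cap J)/|J|^\eta$. Replace $Y$ by $Y\cap J$. This costs a factor $\delta^{O(\eta)}$ in \eqref{D}, and now
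\begin{equation}\label{twoends}
\#(Y\cap J')\lesssim(|J'|/|J|)^\eta\,\#Y\quad\text{for all intervals $J'$ with }|J'|\ge\delta .
\end{equation}
By pigeonholing, we may assume that $|J|=r$ and $\#Y\sim\tau/\delta$ for all the geodesics.

Group the geodesics according to $J$, and according to their position and velocity at the left endpoint $t_J$, known up to small multiples of $r$ and $1$ respectively. Each point of $E$ is used by $O(1)$ groups. Since $\alpha\le1$, it is enough to treat one group.

Translate, and dilate by $1/r$, so that $J$ becomes $[0,1]$. Write the dilated geodesics as $x(t,z)$, where $z=(a,v)=(x(0),\dot x(0))$ ranges over a small cube in $\R^{2m}$. The following properties hold uniformly.

\begin{enumerate}
\item[(a)] All derivatives of $x(t,z)$ are bounded, the map $z\mapsto(x(t,z),\dot x(t,z))$ is bi-Lipschitz, and
\[|t-t'||z-z'|\lesssim|x(t,z)-x(t,z')|+|x(t',z)-x(t',z')|.\]
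\item[(b)] $|\ddot x(t,z)-\ddot x(t,z')|\lesssim r|z-z'|$.
\item[(c)] Put $\rho=r+|t_0-t_J|$. The original positions at time $t_0$ of the geodesics $z$ and $z'$ differ by $O(r|a-a'|+\rho|v-v'|)$.
\item[(d)] Let $W\subset\R^{2m}$ be a subspace of dimension $w\le m$, and let $0<\kappa<1$. For each $z$, the $w$-dimensional Jacobian of $D_zx(t,z)$ on $W$ is $\gtrsim(r\kappa)^{N(w)}$, for all $t$ outside $O(1)$ intervals of length $\kappa$.
\end{enumerate}

The first three follow from the differential equation and the absence of conjugate points. For (d), work before the dilation. The columns of $D_zx$ are the normal Jacobi fields, up to a smooth change of frame and of parameter. By Definition \ref{deftw} and compactness, the time axis splits into $O(1)$ intervals, on each of which some $w\times w$ minor of $D_zx|_W$ has a derivative of order at most $N(w)$ bounded below. The usual sublevel set estimate gives the bound $(r\kappa)^{N(w)}$ outside $O(1)$ intervals of length $r\kappa$. The dilation replaces $D_zx$ by $D_zx\circ\operatorname{diag}(I,r^{-1}I)$, which does not decrease the lower bound.

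Suppose that \eqref{D} fails, with a fixed $\eps$, along a sequence $\delta\to0$ of such configurations. Passing to a subsequence, we have
\[r=\delta^{L+o(1)},\qquad\rho=\delta^{L-K+o(1)},\qquad\tau=\delta^{L+\ell_0+o(1)},\]
with $0\le K\le L\le1$ and $\ell_0\ge0$. Fix any $\ell>\ell_0$, and put
\[T=1-L,\qquad\Lambda=L+\ell .\]
The dilated lattice has spacing $\delta^{T+o(1)}$. Through Section 6 we suppress factors $\delta^{o(1)}$ in distances, volumes and cardinalities.

\subsection{Sizes of random variables}
We consider sequences of random variables with at most $\delta^{-O(1)}$ values. An event is \emph{negligible} if its probability is $O(\delta^\eps)$ for some $\eps>0$. A variable $X$ has \emph{size} $h(X)$ if, for every $\eps>0$, the probability of the value taken by $X$ lies between $\delta^{h(X)+\eps}$ and $\delta^{h(X)-\eps}$ outside a negligible event. Its Shannon entropy is then $\Ent(X)=(h(X)+o(1))\log\frac1\delta$.

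A \emph{refinement} consists of conditioning on an event of probability $\delta^{o(1)}$ and passing to a subsequence. Refinements preserve sizes. Indeed, they increase probabilities by at most $\delta^{-o(1)}$, and the upper bound on the number of typical values controls the mass of those values whose probability drops. Also, any variable acquires a size after a refinement, by dyadic pigeonholing of the probability of its value. We tacitly do this for each of the finitely many tuples of variables that occur.

Put $h(X|Y)=h(X,Y)-h(Y)$ and $I(X;Y|Q)=h(X|Q)-h(X|Y,Q)$. These quantities obey all the Shannon inequalities. The definition also gives the following two facts.

\begin{enumerate}
\item[(E1)] If $Y_1,\dots,Y_k$ are conditionally independent given $X$, then $h(Y_1,\dots,Y_k|X)=\sum h(Y_i|X)$.
\item[(E2)] If a set $\mathcal S$ with at most $\delta^{-h(Y|X)+\eps}$ elements is chosen independently of $Y$ given $X$, then the event $Y\in\mathcal S$ is negligible.
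\end{enumerate}

Choose $Z$ uniformly from $\mathcal Z$, and identify it with its parameter $z$. Choose $t$ uniformly from its set of times, and let $\xi\in E$ be the lattice point nearest to $(t,x(t,Z))$. Then
\[h(\xi|Z)=h(t|Z)=T-\ell_0>T-\ell .\]
Fix the constants
\[S_1=2\cdot10^4,\qquad S=3\cdot10^6 .\]

\begin{proposition}\label{ent}
We have $h(Z)\le\big(2-\frac1{80S}\big)I(Z;\xi)+m\Lambda$.
\end{proposition}

Note that $2-\frac1{80S}\le\frac1\alpha$ and $\#E\ge\delta^{-I(Z;\xi)-(T-\ell_0)+o(1)}$. Letting $\ell\downarrow\ell_0$, we see that Proposition \ref{ent} contradicts the failure of \eqref{D}. So it remains to prove Proposition \ref{ent}.

\subsection{Three inequalities}
For $0\le y\le T$, let $Z_y$ be the dyadic cube of side $\sim\delta^y$ that contains $Z$, and let $z_y$ be its center. Let $v_y$ be the corresponding cube for the coordinate $v$ alone. By (c) and the separation at time $t_0$,
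\begin{equation}\label{far}
h(Z|Z_y)\le m(T-y+K),\qquad h(Z|Z_y,v_T)\le mK\quad\text{if }y\ge T-K .
\end{equation}

The first inequality is the two-point argument.

\begin{lemma}\label{bush}
For $y\le y'\le T$ we have $h(Z_{y'}|Z_y)\le2I(Z_{y'};\xi|Z_y)$.
\end{lemma}

\begin{proof}
We may assume $T>0$. Let $\xi,\xi'$ be conditionally independent copies given $Z_{y'}$, with times $t,t'$. By \eqref{twoends}, the event $|t-t'|\le\delta^\eps$ is negligible. This remains true after refinements, since they increase probabilities by at most $\delta^{-o(1)}$. Both points are within $\delta^{y'}$ of the geodesic $z_{y'}$, so (a) gives $h(Z_{y'}|\xi,\xi')=0$. Therefore $h(Z_{y'}|Z_y)=I(Z_{y'};\xi,\xi'|Z_y)\le2I(Z_{y'};\xi|Z_y)$.
\end{proof}

For subspaces $V_i$, let $|V_1\wedge\dots\wedge V_k|$ be the volume spanned by the union of orthonormal bases of the $V_i$. We need the multilinear variety theorem.

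\begin{theorem}[Zhang \cite{Zh}]\label{zhang}
Let $k\ge2$ and $n_1+\dots+n_k=D$. Let $\mathcal V_i\subset\R^D$ be part of an $n_i$-dimensional algebraic variety of degree $A_i$. Then
\[\int_{\R^D}\Big(\int_{\prod_i(\mathcal V_i\cap B(x,1))}|T_{p_1}\mathcal V_1\wedge\dots\wedge T_{p_k}\mathcal V_k|\,dp\Big)^{\frac1{k-1}}dx\lesssim_D\prod_iA_i^{\frac1{k-1}} .\]
\end{theorem}

A \emph{patch} is the image of a ball of positive dimension under an embedding which, on a larger ball, is uniformly bi-Lipschitz and has uniformly bounded derivatives of each order.

\begin{lemma}\label{multi}
Let $\sigma=\delta^s$ with $s>0$, and let $X$ be a random cube of the $\sigma$-grid in a bounded part of $\R^D$. Let $\zeta_1,\dots,\zeta_k$, where $k\ge2$, be conditionally independent given $(X,Q)$. Suppose that $(\zeta_i,Q)$ determines a patch $H_i$, and that $\sum\dim H_i\le D$. Suppose that, with probability $\delta^{o(1)}$, there are points $p_i\in H_i$ within $\sigma$ of $X$ and subspaces $V_i$ within $\sigma$ of $T_{p_i}H_i$ such that $|V_1\wedge\dots\wedge V_k|\ge\delta^\omega$. Then
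\[(k-1)h(X|Q)\le\sum_iI(X;\zeta_i|Q)+\omega .\]
\end{lemma}

\begin{proof}
Refine to the event in the hypothesis. The identity (E1) persists, since it concerns only sizes. Fix a small $\eps>0$, and put $\sigma'=\sigma\delta^{-\eps}$. We make three modifications.

First, replace the parametrization of $H_i$ by a Taylor polynomial on a $\delta^\eps$-cube of parameters around $p_i$, taken from a fixed grid. Choose the degree so that the $C^1$ error is below $\sigma$.

Second, apply a linear map $\mathrm{Id}+\sigma'B_i$ to each patch. The wedge product of the transformed tangent frames is a polynomial of bounded degree in $(B_1,\dots,B_k)$. For some bounded choice of the $B_i$ the frames span the $V_i$. Hence the wedge product is $\gtrsim\delta^\omega$ for some choice from a fixed finite set of matrices, and we use that choice.

Third, if $\sum\dim H_i<D$, add a coordinate plane of complementary dimension through the center of $X$, chosen so that the wedge product stays $\gtrsim\delta^\omega$.

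We now have $k'\in\{k,k+1\}$ polynomial patches. Label them by variables $\hat\zeta_i$. For $i\le k$, the label records $\zeta_i$ and the choices just made, which adds $O(\eps)\log\frac1\delta$ to the entropy. The label of the extra plane has entropy at most $\Ent(X|Q)+O(1)$ given $Q$.

Fix the value of $Q$, and let $\pi_i$ be the conditional law of $\hat\zeta_i$. Apply Theorem \ref{zhang}, at a scale comparable to $\sigma'$, to unions of patches. Take each patch in a number of slightly translated copies proportional to its probability. The wedge product of the tangent frames is a polynomial of bounded degree in the parameters, so its average over a product of balls controls its value at the center. We obtain
\[\sum_X\Big(\delta^\omega\sum_{\hat\zeta\sim X}\prod_i\pi_i(\hat\zeta_i)\Big)^{\frac1{k'-1}}\le\delta^{-O(\eps)},\]
where $\hat\zeta\sim X$ runs over the tuples that occur together with $X$.

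For any random variable $U$ and function $\phi$, Jensen's inequality gives $\log\sum_ue^{\phi(u)}\ge\Ent(U)+\mathbb E\phi(U)$. Apply this to the inner sum and then to the outer sum, and average over $Q$. The result is
\[(k'-1)\Ent(X|Q)+\Ent(\hat\zeta|X,Q)\le\sum_{i\le k'}\Ent(\hat\zeta_i|Q)+(\omega+O(\eps))\log\tfrac1\delta .\]
If $k'=k+1$, the last term of the sum cancels one copy of $\Ent(X|Q)$. Now use (E1) and let $\eps\to0$.
\end{proof}

For $y\le y'\le T$, consider the change of variables
\begin{equation}\label{resc}
(t,x)\longmapsto\big(t,\ \delta^{-y}(x-x(t,z_y))\big).
\end{equation}
Let $X_{y,y'}$ be the cube of side $\delta^{y'-y}$ that contains the image of $\xi$. It is a function of $(\xi,Z_y)$, and it determines $t$ to within $\delta^{y'-y}$. Hence
\begin{equation}\label{time}
h(X_{y,y'}|Z)\ge y'-y-\ell .
\end{equation}

The next lemma describes the set of directions at a typical point.

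\begin{lemma}\label{profile}
Let $0\le y\le T$, and let $\mathcal Y\subset[y,T]$ be finite. After a refinement, there are numbers $y\le u_1\le\dots\le u_m\le T$ with the following properties.
\begin{enumerate}
\item[(i)] For each $i$, the velocity $\dot x(t,Z)$ is within $\delta^{u_i}$ of an $(i-1)$-dimensional affine subspace determined by $(\xi,Z_y)$.
\item[(ii)] $h(Z_{y'}|\xi,Z_y)\le\sum_i(y'-u_i)_+$ for $y\le y'\le T$.
\item[(iii)] $I(Z_{y'};\xi|Z_y)\ge\sum_i(y'-\ell-u_i)_+$ for $y'\in\mathcal Y$.
\end{enumerate}
\end{lemma}

We call $(u_i)$ a \emph{profile} at level $y$.

\begin{proof}
First give sizes to the tuples formed from $\xi$, $Z$, $Z_y$, $Z_{y'}$ and $X_{y,y'}$, for $y'\in\mathcal Y$. For each value of $(\xi,Z_y)$, let $w_i$ be the infimum of the numbers $w\ge\delta^T$ such that the $w$-neighborhood of some $(i-1)$-dimensional affine subspace contains $\dot x(t,Z)$ with conditional probability at least $1-\frac1{2m}$. Refine by an event depending only on $(\xi,Z_y)$ so that $w_i=\delta^{u_i+o(1)}$. This does not change the conditional laws given $(\xi,Z_y)$.

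We prove (iii). Let $X=X_{y,y'}$, and let $n$ be the number of $i$ with $u_i<y'-\ell$. We may assume $n\ge1$. The image of the geodesic $z_{y'}$ under \eqref{resc} is a patch passing within $\delta^{y'-y}$ of $X$. Its slope at the central time of $X$ is
\[\delta^{-y}\big(\dot x(t,Z)-\dot x(t,z_y)\big)+O(\delta^{y'-y}).\]
Let $i\le n$. By the definition of $w_i$, this slope is at distance at least $\delta^{u_i-y}$ from any prescribed $(i-1)$-dimensional affine subspace, with conditional probability at least $\frac1{2m}$. That holds given $(\xi,Z_y)$, and therefore also given $(X,Z_y)$.

Take $n+1$ copies of $Z_{y'}$, conditionally independent given $(X,Z_y)$, and reveal them one at a time. With probability at least $(2m)^{-n}$, the wedge product of their tangent lines is at least $\prod_{i\le n}\delta^{u_i-y}$. Write $I_0=I(X;Z_{y'}|Z_y)$. Lemma \ref{multi} gives
\[n\,h(X|Z_y)\le(n+1)I_0+\sum_{i\le n}(u_i-y).\]
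By \eqref{time}, $h(X|Z_y)\ge I_0+y'-y-\ell$. Since $I_0\le I(Z_{y'};\xi|Z_y)$, (iii) follows.

Finally, (i) holds with probability at least $\frac12$, and we refine to that event. Given $(\xi,Z_y)$, the velocity then lies in a convex set whose John ellipsoid has $i$-th semiaxis at most $\delta^{u_i}$. This set is covered by $\prod_i\delta^{-(y'-u_i)_+}$ balls of radius $\delta^{y'}$. By (a), this gives (ii).
\end{proof}

\section{Stability of Nikodym Bounds in a Thin Tube}

We first treat geodesics that lie in one tube whose width exceeds the lattice spacing by at most a fixed power of $1/\tau$. The twisting plays no role here.

\begin{lemma}\label{thin}
If $0\le T-y\le S\Lambda$, then
\[h(Z|Z_y)\le\Big(2-\frac1{8S}\Big)I(Z;\xi|Z_y)+m\Lambda .\]
\end{lemma}

\begin{proof}
Write $P=I(Z;\xi|Z_y)$.

Suppose first that $K\le\frac34\Lambda$. We have $h(Z_T|Z_y)\le2m(T-y)\le2mS\Lambda$. So \eqref{far} gives
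\[h(Z|Z_y)\le h(Z_T|Z_y)+\tfrac34m\Lambda\le\Big(1-\frac1{8S}\Big)h(Z_T|Z_y)+m\Lambda,\]
and Lemma \ref{bush} finishes this case.

Now suppose that $K>\frac34\Lambda$. Since $K\le L$, we have $\ell<\frac14\Lambda$. Put
\[y^*=\max(y,T-K),\qquad P_1=I(Z_{y^*};\xi|Z_y),\qquad P_2=I(Z;\xi|Z_{y^*}),\]
so that $P=P_1+P_2$. We claim that
\begin{equation}\label{euclid}
h(v_T|Z_{y^*})\le\tfrac74P_2+m\ell .
\end{equation}

This is trivial if $y^*=T$. Otherwise let $\sigma=\delta^{T-y^*}$ and $X=X_{y^*,T}$. By (b), two geodesics in one cube $Z_{y^*}$ differ by an affine function of $t$, up to an error $\delta^{L+y^*}\le\delta^T$. So after the change of variables \eqref{resc} at level $y^*$, they lie within $\sigma$ of straight lines. The variable $v_T$ records the directions of these lines to within $\sigma$.

In discrete form, Theorem \ref{KT} says the following. If $n$ lines have $\sigma$-separated directions, and each passes within $O(\sigma)$ of $\tau'/\sigma$ cubes from a given collection of $\sigma$-cubes, then the collection has $\gtrsim\sigma^\eps(\tau'/\sigma)(\tau'^mn)^{4/7}$ members.

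Fix a typical value of $Z_{y^*}$. Up to arbitrarily small errors in the exponents, there are at most $\delta^{-h(X|Z_{y^*})}$ typical cubes $X$. A typical geodesic meets at least $\delta^{-h(X|Z)}$ of them, and typical geodesics account for at least $\delta^{-h(v_T|Z_{y^*})}$ directions. By \eqref{time}, we have $\tau'\ge\delta^\ell$. Hence
\[h(X|Z_{y^*})\ge h(X|Z)+\tfrac47\big(h(v_T|Z_{y^*})-m\ell\big).\]
Since $h(X|Z_{y^*})-h(X|Z)\le P_2$, this proves \eqref{euclid}.

Together with \eqref{far} and $K+\ell\le\Lambda$, estimate \eqref{euclid} gives
\begin{equation}\label{split}
h(Z|Z_y)-m\Lambda\le h(Z_{y^*}|Z_y)+\tfrac74P_2 .
\end{equation}
We bound the first term on the right in two ways. By Lemma \ref{bush} it is at most $2P_1$. So the right side of \eqref{split} is at most $2P-\frac14P_2$.

For the second bound, take a profile at level $y$ with $\mathcal Y=\{T\}$. We have $K-\ell\ge\frac12\Lambda$ and $T-\ell-u_i\le S\Lambda$. Lemma \ref{profile} therefore gives
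\begin{align*}
h(Z_{y^*}|\xi,Z_y)&\le\sum_i(T-K-u_i)_+\\
&\le\Big(1-\frac1{2S}\Big)\sum_i(T-\ell-u_i)_+\le\Big(1-\frac1{2S}\Big)P .
\end{align*}
Since $h(Z_{y^*}|Z_y)=P_1+h(Z_{y^*}|\xi,Z_y)$, the right side of \eqref{split} is also at most $(2-\frac1{2S})P+\frac34P_2$. Averaging the two bounds with weights $\frac34$ and $\frac14$ proves the lemma.
\end{proof}

\section{Stability of Nikodym Bounds in Dimension $d$}

Put $s=S_1\Lambda$. The next lemma is where the twisting is used.

\begin{lemma}\label{narrow}
Suppose that $T-y>S\Lambda$. Let $(u_i)$ be a profile at level $y$, and let $n=\#\{i:u_i<y+s\}$. If $n\le0.51m$, then
\[h(Z_{y+s}|Z_y)\le\tfrac32I(Z_{y+s};\xi|Z_y)+0.197\,ns .\]
\end{lemma}

\begin{proof}
If $n=0$, this follows from Lemma \ref{profile}(ii). Otherwise put
\[n'=\min\big(n,\floor{m/2},\ceil{0.45m}\big)\ge1 .\]
If $n'<n$, then $n'\ge0.45m$. Indeed, $\floor{m/2}<n\le0.51m$ forces $m\ge50$. Also $m-2n'+1\ge\max(1,0.1m-1)\ge m/20$. Hence
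\begin{equation}\label{nums}
n-n'\le0.12\,n,\qquad N(2n')\le320\,n .
\end{equation}

By Lemma \ref{profile}(i), the velocity $\dot x(t,Z)$ is within $\delta^{y+s}$ of an $n$-plane determined by $(\xi,Z_y)$. It also lies in a ball of radius $\delta^y$ determined by the same data. Slice the $n$-plane into parallel $n'$-planes with spacing $\delta^{y+s}$, and let $\Pi$ be the slice nearest to the velocity. For $\zeta=(\xi,\Pi)$ we have
\begin{equation}\label{slice}
I(Z_{y+s};\zeta|Z_y)\le I(Z_{y+s};\xi|Z_y)+(n-n')s .
\end{equation}
Write $\xi=(t,x_\xi)$, and set
\[H=\{z\text{ near }Z_y: x(t,z)=x_\xi,\ \dot x(t,z)\in\Pi\}\subset\R^{2m}.\]
By (a), dilating $H$ about $z_y$ by the factor $\delta^{-y}$ gives an $n'$-dimensional patch. The same dilation takes $Z_{y+s}$ to a cube $X$ of side $\sigma=\delta^s$, and the patch passes within $\sigma$ of $X$.

Take three copies $\zeta_1,\zeta_2,\zeta_3$, conditionally independent given $Z_{y+s}$, with times $t_1,t_2,t_3$. Write $D_i=D_zx(t_i,z_{y+s})$. The tangent space of $H_i$ at a point $p$ lies in $\ker D_zx(t_i,p)$. Choosing $p$ nearest to $z_{y+s}$, we find a subspace $V_i\subset\ker D_i$ within $\sigma$ of that tangent space. It is determined by $(Z_{y+s},\zeta_i)$.

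Let $\kappa=\delta^{\ell+\Lambda}$, so that $r\kappa=\delta^{2\Lambda}$. We have $h(t|Z_{y+s})\ge T-\ell$ and $T>\ell+\Lambda$. By (E2), it is negligible for $t_i$ to fall in $O(1)$ intervals of length $\kappa$ that are determined by $Z_{y+s}$ and the earlier copies. We use this twice.

First, we may assume that $|t_1-t_2|\ge\kappa$. By (a), the singular values of $D_2$ on $V_1$ are $\gtrsim|t_1-t_2|$, while $D_2$ vanishes on $V_2$. So $|V_1\wedge V_2|\gtrsim\delta^{2\Lambda n}$.

Second, apply (d) to $W=V_1+V_2$, which has dimension $2n'\le m$. We may assume that the Jacobian of $D_3$ on $W$ is $\gtrsim\delta^{2\Lambda N(2n')}$. Since $D_3$ vanishes on $V_3$, the same lower bound holds for $|W\wedge V_3|$.

By \eqref{nums}, we conclude that $|V_1\wedge V_2\wedge V_3|\gtrsim\delta^{642n\Lambda}$ outside a negligible event. Lemma \ref{multi}, applied in $\R^{2m}$ with $k=3$ and $Q=Z_y$, gives
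\[2h(Z_{y+s}|Z_y)\le3I(Z_{y+s};\zeta|Z_y)+642\,n\Lambda .\]
Now use \eqref{nums} and \eqref{slice}, noting that $0.18+321/S_1<0.197$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ent}]
Let $y_j=js$ and $P=I(Z;\xi)$. For $j=0,1,\dots$ proceed as follows. If $T-y_j\le S\Lambda$, stop. Otherwise take a profile $(u_i)$ at level $y_j$ with $\mathcal Y=\{y_{j+2},T\}$, and put $n_j=\#\{i:u_i<y_{j+1}\}$. If $n_j>0.51m$, stop; if not, pass to $j+1$. Since $s>0$, this stops at some index $j_*$. Put
\[y_*=y_{j_*},\qquad P_*=I(Z;\xi|Z_{y_*}).\]

We claim that
\begin{equation}\label{end}
h(Z|Z_{y_*})\le\Big(2-\frac1{8S}\Big)P_*+m\Lambda .
\end{equation}
If we stopped for the first reason, this is Lemma \ref{thin}. If we stopped for the second, then $s+\ell\le0.01(T-y_*)$, and Lemma \ref{profile}(iii) gives
\[P_*\ge0.51m(T-y_*-s-\ell)\ge0.504\,m(T-y_*).\]
In that case \eqref{end} follows from \eqref{far}.

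The chain rule gives $I(Z_{y_*};\xi)=P-P_*$. By Lemma \ref{bush}, $h(Z_{y_*})\le2(P-P_*)$. So \eqref{end} yields
\begin{equation}\label{first}
h(Z)-m\Lambda\le2P-\frac1{8S}P_* .
\end{equation}

This is enough unless $P_*$ is small, and in that case we use the steps before $j_*$. Let $I_j=I(Z_{y_{j+1}};\xi|Z_{y_j})$. For $j<j_*$, Lemma \ref{profile}(iii) gives
\[n_j(s-\ell)\le I(Z_{y_{j+2}};\xi|Z_{y_j})=I_j+I_{j+1}.\]
Hence $\sum_{j<j_*}n_js\le2PS_1/(S_1-1)$. Summing Lemma \ref{narrow} over $j<j_*$, we get
\[h(Z_{y_*})\le\tfrac32(P-P_*)+0.4P .\]
With \eqref{end}, this gives
\begin{equation}\label{second}
h(Z)-m\Lambda\le1.9P+\tfrac12P_* .
\end{equation}
Use \eqref{first} if $P_*\ge P/10$, and \eqref{second} otherwise. In both cases $h(Z)-m\Lambda\le(2-\frac1{80S})P$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Stability for Oscillatory Integral Bounds}

We prove Theorem \ref{mainosc} by inserting Proposition \ref{disc} into the argument of Wang and Wu \cite{WW}. That argument was adapted to variable coefficients by Gao, Wu and Xi \cite{GWX}. In this section $A\lessapprox B$ means that $A\le C_\eps\lambda^\eps B$ for every $\eps>0$. Put
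\[\vartheta=\frac4{6+c},\qquad p=2+\frac{4\vartheta}m,\qquad p_0=2+\frac4m .\]
It suffices to treat this $p$, since larger exponents follow by interpolation with $L^\infty$.

By a partition of unity, Minkowski's inequality and a dilation, it is enough to prove $\|\mathcal Hf\|_p\lessapprox\|f\|_p$ for
\[\mathcal Hf(x)=\int_{\R^m}e^{i\lambda d_g(x/\lambda,(t_0,y))}a(x/\lambda,y)f(y)\,dy .\]
Here $x\in\R^d$, and all the geodesics involved belong to one chart. The phase is a positive-definite H\"ormander phase, and its characteristic curves are geodesics \cite{DGGZ,GHI}.

Let $\|f\|_{(R)}$ be the largest $L^2$ average of $f$ over a ball of radius $R^{-1/2}$. Let $A(R)$ be the best constant, over all balls $B_R$ of radius $R$, in
\[\int_{B_R}|\mathcal Hf|^p\le A(R)\|f\|_2^2\|f\|_{(R)}^{p-2}.\]
Trivially $A(R)\lesssim R^d$. We shall show that, for each small $\eta>0$,
\begin{equation}\label{rec}
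A(R)\lessapprox A(R^{1-\eta})+R^{C\eta},\qquad\lambda^\eta\le R\le\lambda,
\end{equation}
where $C=C(d)$. Iterating this $O_\eta(1)$ times and letting $\eta\to0$ gives $A(\lambda)\lessapprox1$. A dyadic decomposition of $f$ according to size then gives the theorem.

We use the wave packet decomposition $f=\sum f_T$ on $B_R$; see \cite{GHI}. Each $f_T$ is supported in a cap of radius $R^{-1/2}$, and the $f_T$ are almost orthogonal. On $B_R$, the function $\mathcal Hf_T$ is negligible outside a tube $T$ of width $\lessapprox R^{1/2}$ about a dilated geodesic through the center of the cap. For an $R^{1/2}$-cube $Q$, H\"ormander's $L^2$ estimate gives
\begin{equation}\label{L2}
\int_Q\Big|\sum_T\mathcal Hf_T\Big|^2\lessapprox R^{1/2}\sum_{T\cap Q\ne\emptyset}\|f_T\|_2^2 .
\end{equation}

We also use the variable coefficient refined decoupling theorem of Iosevich, Liu and Xi \cite{ILX}, which extends \cite{GIOW}; see also \cite{GWX}. It states that if the norms $\|f_T\|_2$ are comparable, and $X$ is a union of $R^{1/2}$-cubes each meeting at most $\mu$ of the tubes, then
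\begin{equation}\label{dec}
\int_X\Big|\sum_T\mathcal Hf_T\Big|^{p_0}\lessapprox\mu^{2/m}\sum_T\int|\mathcal Hf_T|^{p_0}w_{B_R}.
\end{equation}
Here $w_{B_R}$ is a rapidly decaying weight adapted to $B_R$.

\begin{proof}[Proof of \eqref{rec}]
Normalize $\|f\|_{(R)}=1$. Discard negligible terms and pigeonhole. We may then assume that the $\|f_T\|_2$ are comparable, and that each cap carries either about $\nu$ wave packets or none. Thus $\|f_T\|_2^2\lesssim R^{-m/2}/\nu$, and $|\mathcal Hf_T|^2\lesssim R^{-m/2}\|f_T\|_2^2\lesssim R^{-m}/\nu$. Combined with the $L^2$ estimate, this gives
\begin{equation}\label{packet}
\int|\mathcal Hf_T|^{p_0}w_{B_R}\lesssim\nu^{-2/m}R^{-1}\|f_T\|_2^2 .
\end{equation}
We may also replace $B_R$ by a collection $X$ of $R^{1/2}$-cubes on which the integrals of $|\mathcal Hf|^p$ are comparable.

Partition $B_R$ into boxes $B$ of side about $R^{1-\eta}$. Say that a pair $(T,B)$ has type $(n_1,n_2)$, with $n_1,n_2$ dyadic, if $T$ meets about $n_1$ cubes of $X$ in $B$, and about $n_2$ boxes have this property for $T$. For a given type, let $\mathbb T_B$ be the set of $T$ for which $(T,B)$ has that type, and put $f_B=\sum_{\mathbb T_B}f_T$. There are $\lessapprox1$ types. So for one of them there is a subcollection $X'\subset X$ with $\#X'\gtrapprox\#X$ such that
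\begin{equation}\label{type}
\int_Q|\mathcal Hf|^p\lessapprox\int_Q|\mathcal Hf_B|^p\qquad\text{whenever }Q\in X',\ Q\subset B .
\end{equation}

If $n_2$ is less than a large constant depending on $d$, then $\sum_B\|f_B\|_2^2\lesssim\|f\|_2^2$ and $\|f_B\|_{(R^{1-\eta})}\lesssim1$. This gives the first term in \eqref{rec}.

Otherwise write $n_1n_2=R^{1/2-e}$, where we may take $e\ge0$ at an acceptable cost. Suppose that the tubes of $\bigcup_B\mathbb T_B$ occupy $N\lesssim R^{m/2}$ caps, and select one tube from each of these caps. We bound $\#X$ from below in two ways.

Each selected tube meets $\gtrsim R^{1-2e}$ pairs of cubes of $X$ at distance $\gtrsim R^{1-\eta}$. Such a pair meets $\lessapprox R^{m\eta}$ selected tubes. Hence
\[\#X\gtrapprox R^{-C\eta}R^{1/2-e}N^{1/2}.\]

Next, undo the dilation and put $\delta=R^{1/2}/\lambda$. Each cap contains $\sim(\lambda/R)^m$ points that are $\delta$-separated. Join each of them by a geodesic to a fixed point on the axis of the selected tube. Inside $\lambda^{-1}B_R$, these geodesics stay within $O(\delta)$ of that axis. Apply Proposition \ref{disc} to these $\sim N(\lambda/R)^m$ geodesics, with $\tau\gtrapprox R^{1-e}/\lambda$ and with $X$ enlarged by a factor $\lessapprox1$. We get
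\[\#X\gtrapprox R^{1/2-e}(R^{-em}N)^\alpha .\]

The number of incidences between a cube $Q\subset B$ of $X$ and a tube of $\mathbb T_B$ is $\lesssim\nu NR^{1/2-e}$ in total. So at least half of the cubes of $X'$ meet at most
\[\mu\lessapprox\nu R^{C\eta+m\gamma/2}\]
tubes of the corresponding $\mathbb T_B$, where $\gamma=\min(\tfrac12,\,1-\alpha+2\alpha e)$. Let $X''$ be the union of these cubes. By \eqref{dec} and \eqref{packet}, summed over the $\lesssim R^{d\eta}$ boxes, and by \eqref{L2},
\begin{align*}
\sum_B\int_{X''\cap B}|\mathcal Hf_B|^{p_0}&\lessapprox R^{C\eta+\gamma-1}\|f\|_2^2,\\
\sum_B\int_{X''\cap B}|\mathcal Hf_B|^2&\lessapprox R^{1-e}\|f\|_2^2 .
\end{align*}
Since $p=2(1-\vartheta)+p_0\vartheta$, H\"older's inequality and \eqref{type} give
\[\int_X|\mathcal Hf|^p\lessapprox R^{C\eta+(1-e)(1-\vartheta)-(1-\gamma)\vartheta}\|f\|_2^2 .\]

It remains to check that $(1-e)(1-\vartheta)\le(1-\gamma)\vartheta$. By our choice of $\vartheta$, we have $(1-\vartheta)/\vartheta=\frac12+\frac c4$. If $e\le c/2$, then $1-\gamma\ge\frac12+\frac c4$, which suffices. If $e>c/2$, then $(1-e)(\frac12+\frac c4)\le\frac12\le1-\gamma$. This proves \eqref{rec}, and with it Theorem \ref{mainosc}.
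\end{proof}

\end{document}
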